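# Essential surfaces in almost all prime knots

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that almost every prime knot is a satellite knot and admits an essential meridional planar surface. Among the prime knots with at most $n$ crossings, the proportion of exceptions is at most $e^{-cn/\log n}$, for some $c>0$ and all large $n$. In particular, the proportion of hyperbolic knots among prime knots tends to zero.

## 1. Introduction

Our subject is how often the exterior of a knot in $S^3$ contains a closed or a meridional essential surface. Such surfaces are well understood for particular families, among them 2-bridge knots [HT], Montesinos knots [O] and alternating knots [Me]. Eudave-Muñoz and Ramírez-Losada [ER] found all the $(1,1)$-knots that have an essential meridional surface. Here we consider all prime knots at once, ordered by crossing number.

Write $E(K)$ for the exterior of a knot $K$. A surface in $E(K)$ is *meridional* if its boundary curves are meridians. Following [ER], a meridional surface which is not boundary parallel is *essential* if it is incompressible and meridionally incompressible. The second condition forbids a disk meeting $K$ once and meeting the surface exactly in its boundary, along a curve which is neither trivial nor boundary parallel there. A *companion space* of $K$ is a submanifold of $\operatorname{int}E(K)$ which is homeomorphic to the exterior of a non-trivial knot and whose boundary is incompressible in $E(K)$. Call $K$ *branched* if it has two disjoint companion spaces, and *unbranched* otherwise. Branched knots are satellites, so hyperbolic knots and torus knots are unbranched.

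The tables suggest that satellites are rare: there are only a few hundred among the more than 350 million prime knots with at most 19 crossings [B]. It was conjectured that the proportion of hyperbolic knots among the prime knots with at most $n$ crossings tends to 1 (see [A]). Malyutin [Ma] showed that this conflicts with other conjectures on the crossing number. Belousov and Malyutin [BM] then disproved it, showing that the upper limit of the proportion of satellites is positive. Their lower bound is smaller than $10^{-17}$, so it leaves open which kind of knot is typical. For diagrams, a pattern theorem is known [C]. The difficulty with knots is that different diagrams may represent the same knot, and that the effect of a local change on the crossing number is unknown.

We prove that the proportion of hyperbolic knots tends to $0$. Let $P(n)$ be the number of prime knots with crossing number at most $n$, and let $U(n)$ be the number of these which are unbranched. We show that for some $c>0$ and all large $n$,
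$$U(n)\le e^{-cn/\log n}\,P(n).$$
A branched prime knot has an essential torus and an essential meridional planar surface. Hence almost every prime knot has both. By contrast, a tunnel number one knot never has such a planar surface [GR].

We begin with a construction which turns a knot with some marked balls into a prime knot that nearly determines the marking (Section 2). We then use it twice (Section 3): to bound $P(n+k)/P(n)$, and to obtain many different prime knots from a single unbranched one. The counting scheme is modelled on Kesten's pattern theorem [K], and local satellite modifications were already used in [Ma] and [BM]. Only upper bounds on crossing numbers are needed. We make no claim about knots with exactly $n$ crossings, or about essential surfaces in a typical hyperbolic knot.

Knots are unoriented and are counted up to isotopy; identifying mirror images changes each count by a factor of at most 2. The letter $C$ denotes a positive absolute constant, which may change from one occurrence to the next.

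## 2. Construction of prime knots from marked knots

**2.1** A *tangle* is a pair $(Y,t)$, where $Y$ is $S^3$ with the interiors of some disjoint balls removed, and $t$ is a proper 1-manifold meeting each boundary sphere in four points. It is *prime* if:

1. every sphere in $Y$ meeting $t$ in 0 or 2 points bounds a ball in $Y$ which misses $t$ or meets it in an unknotted arc;
2. $\partial Y-t$ is incompressible in $Y-t$.

Regard a tangle as an orbifold whose singular set $t$ has order 2. Every sphere meets $t$ an even number of times, so prime means irreducible with incompressible boundary. By innermost disk arguments (compare [L]), a union of prime tangles along boundary spheres is prime, and the gluing spheres are incompressible in it.

Bonahon and Siebenmann [BS] show that a minimal family of disjoint incompressible toric 2-suborbifolds, cutting such an orbifold into atoroidal and Seifert fibered pieces, is unique up to isotopy. We call it the *characteristic splitting*. Disjoint suborbifolds which have incompressible boundary, and whose interiors are hyperbolic of finite volume, are simultaneously isotopic to pieces of it.

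### 2.2 Knobs

Let $Z$ be a copy of the trefoil exterior in the interior of a ball. Let $\nu\subset\partial Z$ be a meridian of the complementary solid torus. Choose two arcs in the ball, missing $Z$, which have odd total linking number with $\nu$ when closed up outside the ball. By Myers [My], they can be homotoped in the complement of $Z$, fixing their ends, so that the exterior of the arcs and $Z$ is irreducible, $\partial$-irreducible and anannular. Call the resulting tangle $R$. It is prime. Indeed, a compressing disk or the annulus of a local knot, once made to meet $\partial Z$ minimally, would give an essential disk or annulus in that exterior.

If a knot misses $Z$ and has odd linking number with $\nu$, then $Z$ is a companion space of it. In particular this holds for every knot containing the tangle $R$.

Let $O$ be the tangle obtained from $S^3$ and the edges of an octahedron by removing small balls around the six vertices. As an orbifold, its interior is the double of the regular ideal octahedron, so it is hyperbolic of finite volume. Glue copies of $R$ to five of its boundary spheres, connecting the strings according to an Euler circuit of the octahedron. The result is a prime tangle $Q$, consisting of two arcs in a ball.

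**2.2.1** A *knob* of a prime knot $K'$ is a ball which meets $K'$ in a tangle homeomorphic to $Q$ and whose boundary is incompressible in the orbifold. We use three facts.

1. The copy of $O$ in a knob is a piece of the characteristic splitting. So any collection of disjoint knobs can be isotoped to be bounded by spheres of one fixed characteristic splitting.
2. A knob contained in another one is isotopic to it. Otherwise, iterating the embedding would give infinitely many disjoint, non-parallel, incompressible spheres in $Q$, contrary to Haken finiteness.
3. Only finitely many mapping classes of the four-pointed sphere $\partial Q$ extend over $Q$. For a homeomorphism of $Q$ preserves $O$ up to isotopy, and Mostow–Prasad rigidity applies to $O$.

### 2.3 Cages

For $s\ge2$, draw in the equatorial disk of the unit ball two concentric $2s$-gons joined by $2s$ radial edges. Double every second edge of the inner polygon, and call the resulting plane graph $H_s$. It has $4s$ vertices, it is 3-edge-connected, and it stays connected when a vertex is deleted. By its *faces* we mean those inside the outer polygon. Join the outer vertices to $2s$ equally spaced points of the equator by radial *legs*. All vertices now have valence four. The graph together with its legs is a *cage*.

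**2.3.1** A *marked knot* $\mathbf K=(K;B_1,\dots,B_r)$, $r\geq 1$, is a knot together with disjoint balls, each with an orientation preserving parametrization by the unit ball. We require $K$ to meet $\partial B_i$ transversely in the $2s_i$ standard points of the equator, where $s_i\ge2$. The *size* of $\mathbf K$ is $v=4\sum s_i$.

Two marked knots are *equivalent* if an orientation preserving homeomorphism of $S^3$ matches their parametrized balls, in some order, and matches the parts of the knots outside the balls. The parts inside the balls are ignored. We say that $\mathbf K$ is *admissible* if every sphere which misses the balls and meets $K$ twice bounds a ball which misses them and meets $K$ in an unknotted arc. A *diagram* of $\mathbf K$ is a diagram on $S^2$ of $K-\bigcup B_i$ in which the balls appear as their equatorial disks.

Given $\mathbf K$, replace each $K\cap B_i$ by a cage. This gives a connected 4-valent graph $G$ with $v$ vertices. Since $G$ is connected, its exterior is irreducible. Fix three ways of gluing $Q$ into a standard ball around a vertex, one for each pairing of the four ends. Glue a copy of $Q$ at every vertex of $G$, following an Euler circuit. The result is a knot $\widehat{\mathbf K}$. We make one such choice for each equivalence class.

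**Lemma 2.3.2.** *If $\mathbf K$ is admissible, then $\widehat{\mathbf K}$ is prime and the $v$ inserted copies of $Q$ are knobs.*

*Proof.* It suffices to show that the tangle $N$, obtained from $(S^3,G)$ by removing the vertex balls, is prime. A sphere missing $G$ bounds a ball missing $G$. Let $\Sigma\subset N$ be a sphere meeting $G$ twice.

Suppose that $\Sigma$ meets one of the graphs $H_{s_i}$. It cannot separate the vertices of this 3-edge-connected graph, so both points lie on one edge. One side of $\Sigma$ then meets $G$ in a subarc of that edge. The subarc is unknotted, because the edge lies on the boundary of a face.

Suppose now that $\Sigma$ misses all the $H_{s_i}$. Take a curve of intersection of $\Sigma$ with a face which is innermost on that face. By parity it bounds a disk in $\Sigma$ missing $G$, so an isotopy removes it. Thus we can make $\Sigma$ miss the faces, and then push it along the legs out of the balls $B_i$. Admissibility gives 2.1(1).

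Finally, a compressing disk for the sphere around a vertex $x$ extends to a sphere which meets $G$ only at $x$ and has two edge ends on each side. This is impossible, since at least three of the four ends lead into the connected graph $H_{s_i}-x$. $\square$

**Lemma 2.3.3.** *Let $\mathbf K$ be admissible. If $\widehat{\mathbf K}$ has crossing number at most $n$, then it has at most $Cn$ knobs up to isotopy. If $K$ is unbranched, then its only knobs are the $v$ inserted ones.*

*Proof.* By 2.2.1(1) we may take the boundaries of all knobs to be disjoint. By 2.2.1(2), no two different knobs are nested. No knob contains the complement of an inserted knob either, since that complement contains another inserted knob. So a knob which is not an inserted one misses all of those, and consequently any two different knobs are disjoint. Each knob contains a companion space. Since $E(\widehat{\mathbf K})$ has a triangulation with at most $Cn$ tetrahedra, Haken finiteness gives the first assertion.

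Suppose there is a knob disjoint from the inserted ones. It contains two disjoint copies $Z_1,Z_2$ of $Z$, with curves $\nu_1,\nu_2$. Their boundaries are incompressible in the irreducible exterior of $G$. So $Z_1\cup Z_2$ can be isotoped there off the faces, and then out of the balls $B_i$. The knots $K$ and $\widehat{\mathbf K}$ differ by a mod 2 cycle contained in these balls. Hence $K$ has odd linking number with each $\nu_j$, and $K$ is branched. $\square$

### 2.4 Recovering the marking

The first step of the next proof, in which linking numbers fix the framing of a graph, goes back to [KSWZ].

**Lemma 2.4.1.** *Let $\mathbf K,\mathbf K'$ be marked knots with graphs $G,G'$. Suppose that a homeomorphism $f:(S^3,G)\to(S^3,G')$ takes each vertex to the corresponding vertex of a cage with the same $s$, and is the identity on each vertex ball in the coordinates of the cages. Then $\mathbf K$ and $\mathbf K'$ are equivalent.*

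*Proof.* The coordinates at the vertices distinguish the legs from the other edges. So $f$ takes each graph $H_{s_i}$ onto a corresponding graph of $G'$. It also preserves orientation. After an isotopy, on a tubular neighborhood of each edge $e$ of $H_{s_i}$ it differs from the identity by some number $t_e$ of full twists.

Let $x,y$ be cycles of $H_{s_i}$, with coefficients $x_e,y_e$. In both graphs, $x$ has linking number zero with the push-off of $y$ from the equatorial disk. Hence $\sum_e t_ex_ey_e=0$. By 3-edge-connectivity and Menger's theorem, each edge lies on two cycles having no other edge in common. So every $t_e$ is zero, and we may assume that $f$ is the identity, in coordinates, near each $H_{s_i}$.

Outside these neighborhoods, the images of the faces of $G$ and the faces of $G'$ form two systems of disks with the same boundary, in an irreducible manifold. They are therefore isotopic relative to the boundary. So we may assume that $f$ is the identity near the disks bounded by the outer polygons. Each $B_i$ is obtained from a regular neighborhood of such a disk by adding a collar in which the legs are vertical. Uniqueness of collars finishes the proof. $\square$

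**Theorem 2.4.2.**

1. *If an admissible marked knot of size $v$ has a diagram with $m$ crossings, then $\widehat{\mathbf K}$ is a prime knot with crossing number at most $m+Cv$.*

*Fix $v$ and a knot $K'$ with crossing number at most $n$. Among the equivalence classes of admissible marked knots of size $v$ with $\widehat{\mathbf K}$ isotopic to $K'$:*

2. *at most $(Cn)^{2v}$ have a single ball;*
3. *at most $C^v$ have all $s_i\le3$ and a representative with $K$ unbranched.*

*Proof.* Part (1) follows from the construction and Lemma 2.3.2.

Each class determines $v$ knobs of $K'$. For each of these knobs it also determines a vertex of some $H_s$, and an isotopy class of parametrization of the boundary sphere. By 2.2.1(1) and Lemma 2.4.1, these data determine the class. By 2.2.1(3) there are at most $C$ choices for each parametrization.

In case (2), Lemma 2.3.3 leaves at most $(Cn)^v$ choices of knobs, and there are $v\le Cn$ choices for each vertex. In case (3) there is only one choice of knobs, and there are at most 20 choices for each vertex. $\square$

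## 3. Counting prime knots

**Theorem 3.1.** *There is $c>0$ such that $U(n)\le e^{-cn/\log n}P(n)$ for all large $n$. Every branched prime knot is a satellite knot and admits an essential meridional planar surface.*

*Consequently, among the prime knots with at most $n$ crossings, the proportion having both an essential torus and an essential meridional planar surface tends to $1$, and the proportion of hyperbolic knots tends to $0$.*

*Proof.* We assume throughout that $n$ is large. By [ES] and [W], the number of prime knots grows at exponential rate at least $2.68$, so $P(n)\ge 2.6^n$.

For every prime knot $K$ fix an orientation and a diagram with the least number of crossings. Call a crossing *peripheral* if its vertical arc is homotopic into $\partial E(K)$. At such a crossing the three Wirtinger generators are equal. As $K$ is non-trivial, some crossing is not peripheral. Fix one, called the *base crossing*, and a small ball $B_0$ around it.

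In a ball which meets $K$ in an unknotted arc, every arc with its ends on $K$ is homotopic into $\partial E(K)$. Hence:

$(*)$ *a sphere which misses $B_0$ and meets $K$ twice bounds a ball which misses $B_0$ and meets $K$ in an unknotted arc.*

**Claim 3.2.** *If $n^{3/4}\le k\le n/5$, then $P(n+k)\le C^kP(n)$.*

*Proof.* Let $K$ be prime with crossing number $N$, where $n<N\le n+k$. By the separator theorem [LT], one can delete at most $CN/\sqrt k$ vertices from a planar graph with $N$ vertices so that every remaining component has at most $k$ vertices. Apply this to the diagram, but delete only the edges incident to those vertices. Start with the component containing the base crossing, and add adjacent components one at a time. We obtain a set of between $2k$ and $3k$ crossings which spans a connected subgraph, and which is joined to the other crossings by $2s\le Cn^{5/8}$ edges. Here $s\ge2$, because in a minimal diagram of a prime knot no circle meeting the diagram twice has crossings on both sides.

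The complement of a regular neighborhood of this subgraph is a union of disks. Let $D_1,\dots,D_h$ be those which meet the diagram, and let $\Omega$ be the part of the diagram outside them. There are at most $C^k$ possibilities for $\Omega$, because the number of plane maps is exponential in the number of edges [T].

For each possibility, fix $h-1$ tubes running above $\Omega$ which join the balls $D_i\times[-1,1]$ into a single ball. Identify this ball with a standard one in which the $D_i$ lie side by side and all $2s$ endpoints lie on the equator. The complementary ball $B$ inherits a parametrization, and it contains $B_0$. The marked knot $(K;B)$ has size $4s$, is admissible by $(*)$, and has a diagram with at most $N-2k\le n-k$ crossings.

The parametrized pair $(B,K\cap B)$ depends only on $\Omega$. So $\Omega$ and the equivalence class of $(K;B)$ determine $K$. Since $s=o(k)$, Theorem 2.4.2(1) shows that the prime knot made from $(K;B)$ has at most $n$ crossings. By Theorem 2.4.2(2),
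$$P(n+k)-P(n)\le C^k\sum_{s\le Cn^{5/8}}(Cn)^{8s}\,P(n).$$
The claim follows, because $n^{5/8}\log n=o(k)$. $\square$

We next choose the places where a knot will be marked. Let $*$ be the upper point of $K$ at the base crossing. Let $\pi=\pi_1E(K)$, based next to $*$, with meridian $\mu$ and peripheral subgroup $\pi_0$. An oriented arc whose ends lie on $K-\{*\}$, and whose interior misses $K$, determines a double coset in $\langle\mu\rangle\backslash\pi/\langle\mu\rangle$: follow $K$ forwards from $*$ to the arc, cross the arc, and follow $K$ backwards to $*$. This double coset is natural under homeomorphisms of $(S^3,K)$ which are the identity near $*$.

For each edge $e$ of the diagram, let $g_e\in\pi$ be the loop which follows the top of $K$ from $*$ to the midpoint of $e$ and returns above the diagram. Then $g_e=1$ for the first edge and $g_e\in\pi_0$ for the last edge. The Wirtinger generator of $e$ is $g_e^{-1}\mu g_e$. Consider a crossing with incoming and outgoing under-edges $x,y$, and incoming and outgoing over-edges $z,z'$. There we have
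$$g_y=g_xg_z^{-1}\mu^{\pm1}g_z,\qquad g_{z'}=g_z, \tag{1}$$
except that the second relation is omitted at the base crossing. Together with $g_e=1$ for the first edge, these relations present $\pi$ on the generators $\mu$ and $g_e$. Indeed, they are a rewriting of the Wirtinger presentation of $K$ cut at $*$.

In each region of the diagram inscribe the polygon whose vertices are the midpoints of its edges. Unless it is a bigon, cut it into triangles by diagonals. The triangles, the bigons and one square around each crossing form a cell decomposition $\Lambda$ of $S^2$. Label the edge of $\Lambda$ going from the midpoint of $e$ to the midpoint of $f$ by
$$u(e,f)=g_eg_f^{-1}.$$
This element represents the double coset of that arc. The labels and $\mu$ generate $\pi$. Up to inversion, the four labels around a crossing lie in a single double coset of $\langle\mu\rangle$, or of $\pi_0$ in the case of the base crossing. At least one side of each square is a side of a triangle, since otherwise the diagram would have two components. So $\pi_0$ and the labels on the triangles generate $\pi$.

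Let $\overline\pi=\pi/\langle\langle\mu^2\rangle\rangle$ be the $\pi$-orbifold group of $K$. The *type* of a triangle is the set of images in $\overline\pi$ of the double cosets of its six oriented sides. Each of these images has at most four elements. The type is *trivial* if all of them equal $\langle\mu\rangle$.

**Claim 3.3.** *For $k\ge2$, the number of prime knots with at most $n$ crossings whose triangles have at most $k$ different types is at most $(Ck)^{Ck}+C2^n$.*

*Proof.* Let $L\subset\overline\pi$ be the set of values taken by the labels. It has at most $24k+8$ elements. Define a group $\Gamma$ with a generator $\mu$ and a generator $[u]$ for each $u\in L$. Impose the following relations:

- $\mu^2=1$;
- those relations $[u][u']=1$ and $[u]=[u']\mu$ which hold in $\overline\pi$;
- the relations read around the triangles of $\Lambda$;
- the relation read around the square at the base crossing.

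Each type contributes at most $24^2$ different triangle relations. So there are at most $Ck$ relations, each of length at most four, and there are at most $(Ck)^{Ck}$ such presentations.

All these relations hold in $\overline\pi$, so there is a homomorphism $\Gamma\to\overline\pi$. We show that it is an isomorphism. The product of the $[u(e,f)]$ around any 2-cell of $\Lambda$ is trivial in $\Gamma$. This is clear for bigons, and it is imposed for the triangles and the base square. For the other squares it follows from $u(x,z)=u(x,z')$ and $u(y,z)=u(y,z')$.

As $S^2$ is simply connected, there are elements $\tilde g_e\in\Gamma$, with $\tilde g_e=1$ for the first edge, such that $[u(e,f)]=\tilde g_e\tilde g_f^{-1}$. They satisfy (1), because $[u(y,z)]=[u(x,z)]\mu$ at every crossing, and $[u(x,z)]=[u(x,z')]$ away from the base crossing. So $g_e\mapsto\tilde g_e$, $\mu\mapsto\mu$ defines a surjection $\overline\pi\to\Gamma$. Its composition with $\Gamma\to\overline\pi$ is the identity, and therefore $\Gamma\cong\overline\pi$.

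By Boileau and Zimmermann [BZ], a prime knot with infinite $\overline\pi$ is determined among prime knots, up to mirror image, by the isomorphism class of $\overline\pi$. This accounts for the first term.

If $\overline\pi$ is finite, then by [BP] and [D] the knot is 2-bridge, or is a Montesinos knot with denominators $(2,3,3)$ or $(2,3,5)$. There are at most $C2^n$ 2-bridge knots with at most $n$ crossings [ES]. Only boundedly many of those Montesinos knots have a given determinant. The determinant is at most the number of spanning trees of a checkerboard graph, hence at most $2^n$. $\square$

Different triangles might be interchanged by a homeomorphism of $(S^3,K)$. For an unbranched knot, a few triangles suffice to prevent this from changing types.

**Claim 3.4.** *Let $K$ be an unbranched prime knot with at most $n$ crossings. There is a set $S_0$ of at most $\log_2n$ triangles with the following property. If a homeomorphism $\phi$ of $(S^3,K)$ is the identity on $B_0$, and $\phi_*$ preserves the double coset of each oriented side of each triangle in $S_0$, then $\phi_*$ is conjugation by a power of $\mu$.*

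*Proof.* Consider the torus decomposition of $E(K)$. Each of its tori bounds a companion space, so no piece has more than two boundary components. The pieces therefore form a chain $X_1,\dots,X_t$, with $\partial E(K)\subset X_1$. Each is hyperbolic, a cable space or a torus knot space [JS], [Th]. Since there are no composing spaces, each successive satellite construction has wrapping number at least 2. By Schubert's theorem [S] each one at least doubles the bridge number, so $t\le\log_2n$.

We first note a property of each piece:

$(**)$ *if an automorphism of $\pi_1X_i$, induced by an orientation preserving homeomorphism, fixes the group of the outer torus elementwise and preserves a second peripheral subgroup, then it is the identity.*

Here the outer torus is the one nearest $K$, and the second subgroup may be a conjugate of the first. If $X_i$ is hyperbolic, the automorphism is conjugation by an isometry which commutes with a rank two parabolic group and fixes a second point at infinity. Such an isometry is trivial. If $X_i$ is Seifert fibered, with fiber $h$, the homeomorphism induces the trivial mapping class on the base orbifold. So the automorphism has the form $x\mapsto yxy^{-1}h^{\epsilon(x)}$, for a homomorphism $\epsilon:\pi_1X_i\to\mathbb Z$. The image of $y$ in the base group normalizes two different boundary subgroups, so $y$ is central. Then $\epsilon$ vanishes on the outer torus, which generates $H_1(X_i;\mathbb Q)$, so $\epsilon=0$.

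Put $A_0=\pi_0$ and $A_i=\pi_1(X_1\cup\dots\cup X_i)$. Let $u_1\notin A_0$ be a label at the base crossing. Its arc can be taken inside $B_0$, so $\phi_*$ preserves its double coset. For $2\le i\le t$ choose a triangle with a label $u_i\notin A_{i-1}$, and let $S_0$ consist of these triangles.

Let $\mathcal T$ be the Bass–Serre tree of the torus decomposition, with a leaf added for each lift of $\partial E(K)$. Let $w_0$ be the leaf stabilized by $\pi_0$, and let $w_1$ be its neighbor. The automorphism $\phi_*$ fixes $\pi_0$ elementwise and induces an automorphism of $\mathcal T$ fixing $w_0$. After composing with conjugation by a power of $\mu$, we may assume that it also fixes $u_1w_0\ne w_0$. It then fixes two neighbors of $w_1$, so it is the identity on $A_1$ by $(**)$.

Suppose that it is the identity on $A_{i-1}$, where $i\ge2$. It sends $u_iw_0$ to $\mu^au_iw_0$ for some $a$. The path from $w_0$ to $u_iw_0$ passes through $w_1$ and then through a neighbor $w\ne w_0$ of $w_1$. As $\phi_*$ fixes $w$, so does $\mu^a$. But $\mu$ is not a Seifert fiber of $X_1$, so no non-trivial power of $\mu$ lies in two peripheral subgroups of $\pi_1X_1$. Hence $a=0$, and the whole path is fixed.

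Since $u_i\notin A_{i-1}$, this path leaves the subtree corresponding to $A_{i-1}$. It does so by entering a lift of $X_i$ through its outer torus, and it then leaves that lift through another boundary component. Translating by an element of $A_{i-1}$ and applying $(**)$, we see that $\phi_*$ is the identity on $A_i$. By induction it is the identity on $A_t=\pi$. $\square$

Fix $\varepsilon>0$ so small that $k=\lfloor\varepsilon n/\log n\rfloor$ satisfies $(Ck)^{Ck}\le2^n$ in Claim 3.3. Let $\mathcal U$ be the set of unbranched prime knots with at most $n$ crossings whose triangles have more than $k$ types.

**Claim 3.5.** *There is a constant $M$ such that $|\mathcal U|\le2^{-j}P(n)$, where $j=\lfloor k/M\rfloor$.*

*Proof.* Let $K\in\mathcal U$. Place a small disk in the middle of each triangle, and push into it a finger of $K$ from each of the three vertices. This can be done for all triangles at once, away from $B_0$ and without creating crossings. Each triangle now has a ball which meets $K$ in three standard arcs. Arcs joining these inside the ball represent the double cosets of the sides of the triangle. Parametrize these balls, with $s=3$, so that the three arcs are always in the same position. Likewise parametrize $B_0$, with $s=2$, so that it contains a standard crossing with $*$ in a standard position.

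Choose $k'=\lceil k/2\rceil$ triangles outside $S_0$ whose types are non-trivial and pairwise different. For each subset $S$ consisting of $j$ of them, let $\mathbf K_S$ be $K$ marked with $B_0$ and with the balls of the triangles in $S_0\cup S$.

The marked knot $\mathbf K_S$ is admissible. Indeed, by $(*)$ a sphere which misses the marked balls and meets $K$ twice bounds a ball which misses $B_0$ and meets $K$ in an unknotted arc. Every arc in that ball has double coset $\langle\mu\rangle$. So the ball contains no marked ball of $S_0\cup S$.

Suppose that two of these marked knots are equivalent. The marked balls have standard contents, so the equivalence matches the knots themselves. Thus both come from the same $K\in\mathcal U$, say $\mathbf K_S$ and $\mathbf K_{S'}$, and the equivalence is a homeomorphism of $(S^3,K)$ which is the identity on $B_0$. If it also takes each ball of $S_0$ to itself, then by Claim 3.4 it preserves every double coset. In that case $S$ and $S'$ have the same types, so $S=S'$. Hence, within an equivalence class, $S$ is determined by saying which marked balls are those of $S_0$, and in which order. It follows that a class contains at most $n^{\log_2n}$ of the $\mathbf K_S$.

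Each $\mathbf K_S$ has size at most $Cj$ and has a diagram with at most $n$ crossings. By parts (1) and (3) of Theorem 2.4.2,
$$|\mathcal U|\binom{k'}{j}\le n^{\log_2n}\,C^j\,P(n+Cj).$$
For fixed $M$ and large $n$ we have $n^{3/4}\le Cj\le n/5$ and $n^{\log_2n}\le2^j$. Claim 3.2 now bounds the right side by $C_1^{\,j}P(n)$, with $C_1$ independent of $M$. On the other hand, $\binom{k'}{j}\ge(k'/j)^j\ge(M/2)^j$. Take $M=4C_1$. $\square$

Claims 3.3 and 3.5, together with $P(n)\geq 2.6^n$, give
$$\frac{U(n)}{P(n)}\le C\Big(\frac{2}{2.6}\Big)^n+2^{-\lfloor k/M\rfloor}\le e^{-cn/\log n}$$
for a suitable $c>0$. It remains to find the surfaces.

**Claim 3.6.** *A branched prime knot $K$ has an essential torus and an essential meridional planar surface.*

*Proof.* Let $Z_1,Z_2$ be disjoint companion spaces. Neither torus $\partial Z_i$ is boundary parallel, because a product $T^2\times I$ contains no companion space. So $K$ is a satellite. Since $K$ is prime and is not a core of the solid torus $S^3-\operatorname{int}Z_i$, no meridian disk of this solid torus meets $K$ exactly once.

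Ignoring $K$, take a meridian disk of $S^3-\operatorname{int}Z_1$ which meets $\partial Z_2$ minimally. Either it misses $Z_2$, or an innermost subdisk is a meridian disk of $S^3-\operatorname{int}Z_2$ which misses $Z_1$. So one $Z_i$, together with a neighborhood of a disk, forms a ball missing the other. Hence there are spheres which miss $Z_1\cup Z_2$ and separate $Z_1$ from $Z_2$. Let $\Sigma$ be one which meets $K$ in the fewest points. It meets $K$ at least four times. Otherwise one of its sides would meet $E(K)$ in a ball or a solid torus containing a companion space.

Suppose that $D$ is a compressing disk or a meridional compressing disk for $\Sigma\cap E(K)$. Remove by isotopy the curves of $D\cap\partial Z_i$ which bound subdisks of $D$ missing $K$. If any curve were left, an innermost one would bound a meridian disk of some $S^3-\operatorname{int}Z_i$ meeting $K$ once. So $D$ misses $Z_1\cup Z_2$. Surgery along $D$ gives two spheres, each meeting $K$ in fewer points than $\Sigma$ does. One of them separates $Z_1$ from $Z_2$, a contradiction. Hence $\Sigma\cap E(K)$ is essential. $\square$

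Theorem 3.1 is proved. $\square$
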